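\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ur}{\underline r}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Formation of vacuum in isentropic gas]
{Formation of vacuum and blowup of total variation in isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lipschitz continuous solution of the p-system with convex pressure cannot
reach vacuum in finite time. We prove that this fails after shocks appear. For
every $\gamma>1$ we construct a smooth, genuinely nonlinear pressure law,
comparable to $v^{-\gamma}$ together with its first two derivatives, and
Lipschitz data with uniformly positive density, for which an entropy solution
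reaches vacuum at a finite time $T$. The solution has finitely many shocks on
each interval $[0,T']$ with $T'<T$. The same method gives exact solutions whose
total variation blows up in finite time. This happens for every $\gamma$-law
gas if the initial density may vanish at one point. For a suitable convex
pressure it happens with density uniformly positive up to the blowup time.
\end{abstract}

\maketitle

\section{Introduction}
We study the p-system of isentropic gas dynamics,
\begin{equation}\label{ps}
v_t-u_x=0,\qquad u_t+p(v)_x=0,\qquad (u,v)(x,0)=(u_0,v_0)(x).
\end{equation}
Here $x\in\R$ is the Lagrangian coordinate, $u$ is the velocity and $\rho=1/v$
is the density. All pressure laws in this paper are smooth on $(0,\infty)$ and
satisfy, for some $\gamma>1$ and some $K$,
\begin{equation}\label{press}
p''\ge0,\qquad K^{-1}\le -v^{\gamma+1}p'(v)\le K,\qquad p(\infty)=0.
\end{equation}
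The model case is the $\gamma$-law $p=v^{-\gamma}$. The system is genuinely
nonlinear where $p''>0$. The sound speed and the Riemann invariants are
\[
c=\sqrt{-p'(v)},\qquad s=u+h,\qquad r=u-h,\qquad\text{where}\quad
h(v)=\int_v^\infty\sqrt{-p'} .
\]
Vacuum corresponds to $h=0$. In smooth regions $s_t+cs_x=0$ and $r_t-cr_x=0$.

Glimm's theorem \cite{Glimm} gives global solutions for data of small
variation. The large data results of Nishida \cite{Nishida} and Bakhvalov
\cite{Bak} do not cover $\gamma>1$. Two questions stand in the way of a large
data theory. Can the density reach zero in finite time? Can the total variation
become infinite in finite time? They are related, since Liu and Smoller
\cite{LS} showed that Glimm's interaction estimates fail near vacuum.

The first question is well understood when there are no shocks. Lin \cite{Lin}
obtained the bound $v\le \max v_0+Lt$ for rarefactive solutions. Chen, Pan and
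Zhu \cite{CPZ} proved it for all Lipschitz continuous solutions of the
$\gamma$-law system with $1<\gamma<3$. Chen \cite{Chen} then derived it from the
fact that an upper bound on $s_x$ and $r_x$ is preserved in time. That argument
works for every convex pressure, see \eqref{decomp} below. It stops working
when shocks merge, because merging shocks emit centered rarefaction waves.

On the second question, Jenssen \cite{Jenssen} and Baiti and Jenssen \cite{BJ}
found blowup for special $3\times3$ systems with no strictly convex entropy. For
the p-system, Bressan, Chen and Zhang \cite{BCZ1,BCZ2}, and the same authors with
Zhu \cite{BCZZ} for general pressure laws, constructed \emph{approximate}
solutions with unbounded variation. In these examples the wave strengths are
exact but the wave speeds are not. Krupa \cite{Krupa} used convex integration to
obtain weak solutions of infinite variation, which are admissible in the sense
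of Liu rather than in the sense of the energy inequality. Bressan
\cite[Open Problem \#1]{Bressan} asks for an entropy solution whose variation
blows up, for a strictly hyperbolic system with a strictly convex entropy.

We show that both kinds of breakdown occur for exact solutions of \eqref{ps}, in
the following class.

\begin{definition}\label{def1}
A \emph{BV solution} on $[0,T)$ is a weak solution of \eqref{ps} satisfying the
energy inequality
\[
\Big(\frac{u^2}2+\int_v^\infty p\Big)_t+(pu)_x\le0,
\]
such that $u$, $v$, $\rho$ and their total variations in $x$ are bounded on
$[0,T']$ for each $T'<T$. It has \emph{finitely many shocks} if, for each
$T'<T$, it is locally Lipschitz in $\R\times[0,T']$ outside finitely many
Lipschitz curves. Initial data are \emph{compressive} if $s$ and $r$ are
nonincreasing in $x$, and constant near $x=-\infty$ and near $x=+\infty$.
\end{definition}

For compressive data the density cannot decrease while the solution is
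Lipschitz. Our main theorem says that it can later drop to zero.

\begin{theorem}\label{main}
For every $\gamma>1$ there is a smooth pressure law with
\begin{equation}\label{comparable}
K^{-1}\le(-1)^jv^{\gamma+j}p^{(j)}(v)\le K\qquad (v>0,\quad j=0,1,2)
\end{equation}
and the following property. For every sufficiently small $\nu>0$ there are
Lipschitz compressive data with $\rho_0$ bounded above and away from zero, a
time $T<\infty$, and a BV solution on $[0,T)$ with finitely many shocks, such
that $u$ and $\rho$ are bounded on $\R\times[0,T)$ and, for some constant $K'$,
\[
(T-t)^\nu/K'\le\rho(0,t)\le K'(T-t)^\nu .
\]
\end{theorem}

Thus no lower bound on the density of entropy solutions follows from the
standard hypotheses $p'<0<p''$, even together with power bounds on $p$, $p'$ and
$p''$. In Theorem \ref{main} the variation of $v$ blows up because $v$ does. In
the next two theorems the variation of bounded quantities blows up.

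\begin{theorem}\label{BV}
Let $\gamma>1$. In each of the following two settings there are a pressure law
satisfying \eqref{press}, compressive data with $\rho_0$ bounded away from zero,
and a BV solution on a finite interval $[0,T)$, with $u$ and $\rho$ bounded on
$\R\times[0,T)$, such that
\begin{equation}\label{blow}
\lim_{t\uparrow T}\TV u(\cdot,t)=\lim_{t\uparrow T}\TV\rho(\cdot,t)=\infty .
\end{equation}
\begin{itemize}
\item[(a)] $p''>0$ everywhere, the data are Lipschitz, and the solution has
finitely many shocks.
\item[(b)] $p=v^{-\gamma}$ outside a compact subset of $(0,\infty)$, $p''>0$
except on one compact interval, the data are continuous, and
$\inf_{\R\times[0,T)}\rho>0$.
\end{itemize}
\end{theorem}

In case (b) the solution stays in a compact set on which \eqref{ps} is strictly
hyperbolic and the energy is uniformly convex. So the p-system itself provides
an example of the kind asked for in \cite{Bressan}.

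The last theorem concerns the $\gamma$-law. It shows that a lower bound on the
density cannot be dispensed with in a BV theory. Since the data touch vacuum, we
state it in the Eulerian coordinate $y$.

\begin{theorem}\label{gamma}
For every $\gamma>1$ the system
\[
\rho_t+(\rho u)_y=0,\qquad(\rho u)_t+(\rho u^2+\rho^\gamma)_y=0
\]
has a bounded weak solution on a finite interval $[0,T)$ which satisfies the
energy inequality and has the following properties. The data are compressive and
their Riemann invariants are Lipschitz in $y$. The density is positive except at
$y=0$. The variations of $u$ and $\rho$ are bounded on $[0,T']$ for each $T'<T$,
and \eqref{blow} holds.
\end{theorem}

The pressure laws in Theorems \ref{main} and \ref{BV} are modifications of the
$\gamma$-law. We make no claim about the $\gamma$-law itself with uniformly
positive initial density, and we do not discuss uniqueness.

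The proofs have two ingredients. The first is a finite wave pattern, which we
call a cycle. Two pairs of shocks converge on a gas at rest, cross and merge.
The rarefaction waves created by the merging then cross and leave a gas at rest.
The wave diagram is close to the one in \cite[Section 4]{BCZ1}. We show that if
one arc of the graph of $v^{-\gamma}$ is replaced by a slightly convex chord,
then the final density can be lower than the initial one.

The second ingredient, Lemma \ref{insert}, allows us to repeat the cycle. A
compression wave which focuses at a prescribed point can be continued into the
past, exactly, through all the waves emitted by earlier cycles. This needs no
smallness and does not disturb those cycles. So the shocks for each new cycle can
be supplied by the initial data. What must be controlled is the total size of the
added compression waves. A shock of strength $d$ contributes at most $d$ to it,
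and only $O(d^3)$ if the crossing takes place at moderate density. The first
bound gives vacuum. The second leaves room for infinite variation.

Section 2 contains the exact interactions that we need. Section 3 describes the
construction from the past. Theorem \ref{main} is proved in Section 4, and
Theorems \ref{BV} and \ref{gamma} in Section 5.

\section{Exact wave interactions}
From now on we regard $c$ as a function of $h\in(0,\infty)$. Then
$c'=dc/dh=p''/(2c^2)\ge0$. The letter $K$ denotes constants which may change
from line to line.

\subsection{Continuous solutions}
Let $\partial_\pm=\partial_t\pm c\partial_x$. Differentiating the equations for
$s$ and $r$ gives
\begin{equation}\label{decomp}
\partial_+s_x=\frac{c'}2s_x(r_x-s_x),\qquad
\partial_-r_x=\frac{c'}2r_x(s_x-r_x).
\end{equation}
Since $\partial_+h=-cr_x$, this yields Lax's equation \cite{Lax}
\[
\partial_+(\sqrt c\,s_x)=-\frac{c'}{2\sqrt c}(\sqrt c\,s_x)^2,
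\]
and similarly for $r_x$. If $c'>0$, a large gradient of either sign therefore
blows up in a short time, either forward or backward. We use this in the
following form.

\begin{itemize}
\item[(L)] Suppose that a solution is continuous in a disc and smooth between
finitely many characteristics, and that $v$ lies in a compact interval on which
$p''>0$. Then its Lipschitz constant in the concentric disc of half the radius
is bounded in terms of the radius and the interval.
\end{itemize}

\subsection{Shocks}
The subscripts $a$ and $b$ refer to the states ahead of and behind a shock. For
$v_a>v_b$ let
\[
f(v_a,v_b)=\sqrt{\big(p(v_b)-p(v_a)\big)(v_a-v_b)},\qquad
\sigma=\frac{f}{v_a-v_b},\qquad g=f-(h_b-h_a).
\]
A forward shock has speed $\sigma$ and $u_b-u_a=f$. A backward shock has speed
$-\sigma$ and $u_b-u_a=-f$. Because $p$ is convex, these shocks satisfy the
energy inequality, and $c_a\le\sigma\le c_b$. The identity
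\begin{equation}\label{CS}
f^2-(h_b-h_a)^2=\frac12\int_{v_b}^{v_a}\!\!\int_{v_b}^{v_a}
\Big(\sqrt{-p'(v)}-\sqrt{-p'(w)}\Big)^2dv\,dw
\end{equation}
shows that $g\ge0$. The Riemann invariants jump as follows:
\begin{equation}\label{jumps}
\begin{aligned}
&\text{forward shock:}&& s_b-s_a=f+h_b-h_a,&& r_b-r_a=g,\\
&\text{backward shock:}&& r_a-r_b=f+h_b-h_a,&& s_a-s_b=g.
\end{aligned}
\end{equation}
In particular, where $p''>0$, the Riemann problem with left state $(s_a,r_a)$
and right state $(s_a,r_b)$, $r_b<r_a$, is solved by a backward shock and a
centered forward rarefaction wave. All our backward shocks are created in this
way.

\begin{lemma}\label{Phi}
Fix $s_a<s_b$ and let $d=s_b-s_a$. For each $r<s_b$ there is a unique $\Phi(r)$
such that $(s_a,\Phi(r))$ and $(s_b,r)$ are the states ahead of and behind a
forward shock. The function $\Phi$ is smooth, $\Phi'>0$, and:
\begin{itemize}
\item[(i)] $r-d\le\Phi(r)\le r$.
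\item[(ii)] If $v_a$ and $v_b$ lie in a compact interval $I$, then
$\Phi(r)\ge r-Kd^3$, where $K$ depends only on the restriction of $p$ to $I$.
\item[(iii)] If $r<s_a$ and $p$ is affine between the states $(s_a,r)$ and
$(s_b,r)$, then $\Phi(r)=r$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $h_b=(s_b-r)/2$, we must solve $f+h_b-h_a=d$ for $h_a\in(0,h_b)$. The left
side has positive derivative in $h_b$ and negative derivative in $h_a$. It
vanishes at $h_a=h_b$ and tends to infinity as $h_a\to0$. So $h_a$ is a smooth
function of $h_b$ with positive derivative, and $\Phi(r)=s_a-2h_a=r-g$. Part (i)
follows from $0\le g\le d$. By \eqref{CS} we have $g\le K(h_b-h_a)^3$, which
gives (ii). In case (iii) the two given states satisfy $f=h_b-h_a=d/2$.
\end{proof}

\subsection{Two simple waves}
We use Riemann's linearization, see \cite[Section 82]{CF}. Let $r=r(\xi)$ and
$s=s(\eta)$ be smooth on a rectangle, with $s>r$. Then $c$ is a known function
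of $(\xi,\eta)$. We look for $x$ and $t$ with
\begin{equation}\label{forms}
dx=A\,d\xi-B\,d\eta,\qquad c\,dt=A\,d\xi+B\,d\eta .
\end{equation}
Such functions exist exactly when
\begin{equation}\label{goursat}
A_\eta=-B_\xi=\frac{c_\eta A-c_\xi B}{2c}.
\end{equation}
This linear system has a unique smooth solution, obtained by iteration, if $A$
is given on a side $\eta=\text{const}$ and $B$ on a side $\xi=\text{const}$.

Suppose that $A,B>0$. Then the Jacobian $2AB/c$ is positive. Also, $t$ increases
in both variables, while $x$ increases in $\xi$ and decreases in $\eta$, so the
map $(\xi,\eta)\mapsto(x,t)$ is injective. Hence $s$ and $r$ form a smooth
solution on its image. The curves $\eta=\text{const}$ are the forward
characteristics and the curves $\xi=\text{const}$ are the backward ones.

\begin{lemma}\label{reflect}
Consider a backward rarefaction wave centered at $M=(x_M,t_M)$, $x_M>0$, with
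$(u,h)=(0,h_+)$ on its left and $h=h_*$ on its right. Assume that $c'>0$ on
$[h_*,h_+]$ and that $2h_*-h_+=h(V')$ for some $V'<\infty$. Then the wave is
reflected at a wall $x=0$, where $u=0$, as a forward simple rarefaction wave
with the state $(u,v)=(0,V')$ behind it. At the wall the reflection lasts for a
time
\begin{equation}\label{duration}
\Delta\le x_M\,V'\max_{[h_*,h_+]}\frac{c'}{2c}.
\end{equation}
\end{lemma}

\begin{proof}
Take $r=2\xi-h_+$ and $s=h_+-2\eta$ with $0\le\xi,\eta\le h_+-h_*$. Then
$h=h_+-\xi-\eta\ge h(V')$. In the centered wave $x=x_M-c(t-t_M)$. Along the
first reflected characteristic $\eta=0$ we have $dx=c\,dt$, so $(t-t_M)\sqrt c$
is constant and $x=x_M(1-\sqrt{c/c(h_+)})$. Thus
\[
0<A(\xi,0)=\frac{x_Mc'}{2\sqrt{c\,c(h_+)}}\le
\bar A:=x_M\max_{[h_*,h_+]}\frac{c'}{2c}.
\]
Prescribe $B(0,\eta)=A(\eta,0)$. System \eqref{goursat} reads
\[
A_\eta=\frac{c'}{2c}(B-A),\qquad B_\xi=\frac{c'}{2c}(A-B).
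\]
It preserves positivity and has the constants $A=B$ as solutions. Hence
$0<A,B\le\bar A$. By symmetry $x=0$ on the diagonal, where $u=\xi-\eta=0$. We
keep the half $\xi\ge\eta$, and continue the forward characteristics from the
side $\xi=h_+-h_*$ as diverging straight lines. On the diagonal
$dt\le\bar A|dh|/c=\bar A\,dv$, which gives \eqref{duration}.
\end{proof}

\section{Compression waves from the past}
In the constructions we work in $x>0$, $t<0$, and the singularity will be at the
origin. At the end we extend $u$ as an odd and $v$ as an even function of $x$,
and translate the time. In this section a solution is a weak solution in $x>0$
which satisfies the energy inequality.

An \emph{outgoing wave} is a straight forward shock, or a smooth forward simple
wave with $s_x>0$, between two constant states. Our solutions emit outgoing
waves $W_1,W_2,\dots$, each to the left of the previous one. Let $s_{j-1}$ and
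$s_j$ be the values of $s$ ahead of and behind $W_j$. These values will never be
changed. If $W_j$ is a shock, let $\Phi_j$ be the function of Lemma \ref{Phi}.
Otherwise let $\Phi_j$ be the identity.

To keep the waves apart we fix lower barriers $\ur_j<s_j$ and speeds $\bar c_j$
such that
\begin{equation}\label{barrier}
\Phi_j(\ur_j)\ge\ur_{j-1},\qquad
\bar c_j\ge c\Big(\frac{\max(s_{j-1},s_j)-\ur_{j-1}}2\Big),
\end{equation}
and disjoint triangles
\begin{equation}\label{zones}
Z_j=\{t\le0,\ x\ge\alpha_j,\ x+\bar c_j|t|\le\beta_j\},\qquad
0<\beta_{j+1}<\alpha_j<\beta_j .
\end{equation}
Note that $\ur_0\le\ur_1\le\cdots$ by Lemma \ref{Phi}(i). A curve which starts in
$Z_j$ and has speed in $[0,\bar c_j]$ stays in $Z_j$ until $t=0$. If $W_j$ issues
from a point $(x,t)$, we always take $\alpha_j=x$ and $\beta_j=x+\bar c_j|t|$.

\begin{definition}
A solution defined for $t<t_Q$ is \emph{ready at $Q=(x_Q,t_Q)$, with $m\ge0$
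waves}, if there is a backward characteristic $\Gamma$, traced from $Q$ to
$t=-\infty$, with the following properties. It crosses $W_m,\dots,W_1$ in this
order, $\Gamma\cap W_j\subset Z_j$, and $x_Q<\alpha_m$ if $m\ge1$. To the right
of $\Gamma$ the solution consists only of these outgoing waves and constant
states. We write $r(Q)$ for the value of $r$ on $\Gamma$ near $Q$.
\end{definition}

\begin{lemma}\label{insert}
Let a solution be ready at $Q$ with $m$ waves. Let $\ur_m\le\hat r<r(Q)$, and
assume that $p''>0$ between the states $(s_m,r(Q))$ and $(s_m,\hat r)$. Then the
solution can be changed to the right of $\Gamma$, for $t<t_Q$, so that there it
consists of a backward compression wave which crosses $W_1,\dots,W_m$ and
focuses at $Q$, followed by outgoing waves and constant states. At time $t_Q$
the state just to the right of $x_Q$ is $(s_m,\hat r)$. To the right of $\Gamma$
the new solution is piecewise smooth, and:
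\begin{itemize}
\item[(a)] $s$ changes only across the waves $W_j$, monotonically from $s_j$ to
$s_{j-1}$. The wave $W_j$ lies in $Z_j$ and has speeds at most $\bar c_j$.
\item[(b)] $r$ is nonincreasing in $x$, $r\ge\ur_0$, and $h\ge\min_\Gamma h$.
\end{itemize}
\end{lemma}

\begin{proof}
We label the new backward characteristics by $\xi\in[0,1]$, where $\xi=0$ is
$\Gamma$. Where $s=s_j$, the characteristic $\xi$ will carry the value
$r_j(\xi)$ defined by
\[
r_m(\xi)=(1-\xi)r(Q)+\xi\hat r,\qquad r_{j-1}=\Phi_j\circ r_j .
\]
By Lemma \ref{Phi} and \eqref{barrier} we have $r_j'<0$ and $r_j\ge\ur_j$. Hence
all sound speeds in or next to $W_j$ will be at most $\bar c_j$.

\smallskip\noindent{\bf Step 1.}
We pass through the waves in the order $j=m,\dots,1$. Before stage $j$ we have a
backward simple wave with states $(s_j,r_j(\xi))$. Its characteristics are the
half-lines
\[
t=\tau(\xi)-\frac{x}{c(\xi)},\qquad x>x_0(\xi),
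\]
where $c(\xi)$ is the sound speed of the state, so that $c_\xi\ge0$. We assume
inductively that $x_0<\alpha_j$, that $t<t_Q$ on the half-lines, and that
\begin{equation}\label{spread}
\tau_\xi+\frac{x\,c_\xi}{c^2}>0\qquad\text{for }x>x_0(\xi).
\end{equation}
Condition \eqref{spread} says that $t$ increases with $\xi$ at fixed $x$. For
$j=m$ we take the half-lines from $Q$. The left side of \eqref{spread} is then
$(x-x_Q)c_\xi/c^2$, which is positive because $p''>0$.

\smallskip\noindent{\bf Step 2.}
We continue the rear edge of $W_j$ from $\Gamma$ through this simple wave. Its
speed $\sigma(\xi)$ is $c(\xi)$ if $W_j$ is a rarefaction wave. Otherwise it is
the speed of the shock between $(s_j,r_j(\xi))$ and $(s_{j-1},r_{j-1}(\xi))$.
Its position $x(\xi)$ solves the linear equation
\[
\Big(\frac1\sigma+\frac1c\Big)x_\xi=\tau_\xi+\frac{x\,c_\xi}{c^2},
\qquad x(0)\ge\alpha_j .
\]
The solution exists on $[0,1]$, and $x_\xi>0$ by \eqref{spread}. So the edge
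meets every half-line, and does so before time $t_Q$. We cut off the simple wave
at this curve. If $W_j$ is a shock, the curve is its new path, and the jump
conditions hold by the definition of $\Phi_j$.

If $W_j$ is a rarefaction wave, parametrize it by $s=s(\eta)$, $s'<0$, with front
edge $\eta=0$ and rear edge $\eta=1$. We solve \eqref{goursat} with
$r=r_j(\xi)$. The data are $B(0,\eta)>0$, given by the old solution on $\Gamma$,
and $A(\xi,1)=x_\xi>0$. Since $c_\eta\le0\le c_\xi$, the system reads
\[
-A_\eta=B_\xi=\frac{|c_\eta|A+|c_\xi|B}{2c}.
\]
All terms of the iteration from these two sides are nonnegative. Hence $A,B>0$,
and we obtain a smooth solution in the crossing region. There $t<t_Q$, since $t$
increases with $\eta$. In both cases the crossing takes place in $Z_j$, by the
bound on the speeds.

\smallskip\noindent{\bf Step 3.}
From the front edge of $W_j$ draw into the past the backward half-lines with
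states $(s_{j-1},r_{j-1}(\xi))$. Along that edge both $x$ and $t$ have positive
derivative in $\xi$, so \eqref{spread} holds at the starting points. It holds
for larger $x$ because $c_\xi\ge0$. The starting points satisfy
$x\le\beta_j$, which is less than $\alpha_{j-1}$ if $j>1$. This completes stage
$j$. After stage $1$ the half-lines run to $t=-\infty$.

Each curve $\xi=\text{const}$ is now a graph $t=t(x,\xi)$ over $x\ge x_Q$, and
$t(x,\xi)$ is strictly increasing in $\xi$ for $x>x_Q$. So the pieces fill the
strip between $\Gamma$ and the curve $\xi=1$ without overlap.

\smallskip\noindent{\bf Step 4.}
To the right of the curve $\xi=1$, continue each shock, and each characteristic
of a rarefaction wave, as a straight line. The lines of one rarefaction wave do
not converge. Different waves do not meet, since they stay in the disjoint
triangles $Z_j$. Between them put the constant states $(s_j,r_j(1))$.

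Property (a) is now clear. The function $r$ decreases with $x$ in the new wave,
and does not increase across a forward shock by \eqref{jumps}. Finally, each new
state is obtained from a state on $\Gamma$ by lowering $r$ at fixed $s$. This
gives (b).
\end{proof}

We call this operation \emph{inserting the value $\hat r$ at $Q$}. We shall
perform it infinitely many times.

\begin{definition}
A \emph{cascade} consists of points $Q_n=(x_n,t_n)\to(0,0)$, with $t_n$
increasing, and solutions $U_n$ defined for $t<t_n$, such that:
\begin{itemize}
\item $U_n$ is ready at $Q_n$, with characteristic $\Gamma_n$ and $m_n$ waves,
where $m_1=0$ and $m_n\to\infty$;
\item for $t<t_n$, $U_{n+1}$ is obtained from $U_n$ by an insertion at $Q_n$;
\item $\sup_js_j<\infty$.
\end{itemize}
\end{definition}

\begin{lemma}\label{limit}
Given a cascade, there is a solution $U$ in $x>0$, $t<0$, which for $t<t_n$
agrees with $U_n$ to the left of $\Gamma_n$ and has the following properties.
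\begin{itemize}
\item[(i)] For $t<t_n$ and to the right of $\Gamma_n$, the variations of $s$ and
$r$ are bounded, $\ur_0\le r<s\le\sup s_j$, and $h\ge\min_{\Gamma_n}h$. If
$p''>0$ everywhere, then $U$ is locally Lipschitz in this region outside finitely
many Lipschitz curves.
\item[(ii)] For $t<t_1$ and to the right of $\Gamma_1$, we have $s=s_0$, and $r$
is continuous, nonincreasing in $x$ and constant for large $x$.
\item[(iii)] If $\sum|s_j-s_{j-1}|=\infty$, then $\TV u$ and $\TV h$ tend to
infinity as $t\uparrow0$.
\item[(iv)] Suppose in addition that $p''>0$ everywhere and that some $r_\infty$
satisfies $\sup\ur_j\le r_\infty<\inf s_j$ and $r_\infty<r(Q_n)$ for all $n$.
Then $U$ can be chosen so that $\TV\rho\to\infty$ as well.
\end{itemize}
\end{lemma}

\begin{proof}
The wave inserted at $Q_n$ lies to the left of $\Gamma_{n+1}$, since only
outgoing waves lie to its right. So for $N>n$ and $t<t_n$, the solution $U_N$
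agrees with $U_n$ to the left of $\Gamma_n$. To the right of $\Gamma_n$ it has
properties (a) and (b) of Lemma \ref{insert}, with $m_n$ waves. These give the
bounds in (i), uniformly in $N$. By Helly's theorem and a diagonal argument, a
subsequence converges in $L^1_{loc}$, for every $t<0$, to a solution $U$. The
finitely many shock curves in (i) are uniformly Lipschitz, so we may assume that
they converge uniformly. Away from their limits we apply (L). This proves (i).

Let $\bar c=c\big((\sup s_j-\ur_0)/2\big)$. The wave inserted at $Q_n$ lies in
$x\le x_n+\bar c|t|$. For $t<t_1$ there are no outgoing waves to the right of
$\Gamma_1$. At such a time an insertion changes the continuous monotone function
$r$ only on the half-line where it equals its minimum. These minima decrease and
are bounded below, so the convergence is uniform. This proves (ii).

For (iii) fix $J$. Let $t$ be close to $0$, and choose $n$ with
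$t_{n-1}\le t<t_n$. Then $m_n\ge J$ and $x_n+\bar c|t|<\alpha_J$. So at time $t$
the half-line $x\ge\alpha_J$ lies to the right of $\Gamma_n$. On it $r$ is
monotone and bounded, and $s=s_j$ on $(\beta_{j+1},\alpha_j)$ for $1\le j<J$.
Hence the variations of $2u=s+r$ and $2h=s-r$ on this half-line are at least
$\sum_{1<j<J}|s_j-s_{j-1}|-K$, with $K$ independent of $J$.

For (iv), insert the value $r_\infty$ at $Q_N$ in $U_N$ before passing to the
limit. The arguments above still apply, with the continuity in (ii) now given by
(L). In addition $r\le r_\infty$ for $x>x_N+\bar c|t|$. So on the half-line just
used, $h$ lies in a fixed compact subset of $(0,\infty)$. There $\TV\rho$ and
$\TV h$ are comparable.
\end{proof}

\section{Formation of vacuum}
\subsection{The cycle}
In this section $x=0$ is a wall, and states are written as $(u,v)$. Let $b>0$,
and let $v_0>v_1>\dots>v_4$ be numbers with
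\begin{equation}\label{chain}
f(v_i,v_{i+1})=b,\qquad i=0,1,2,3 .
\end{equation}
This is the recurrence which defines the standard states of the polygonal scheme
in \cite{Lin,CPZ}. Assume that $p''>0$ on $[v_4,\infty)$. Write $h_i=h(v_i)$ and
$\sigma_i=b/(v_i-v_{i+1})$. By convexity $\sigma_0<\sigma_1<\sigma_2<\sigma_3$.

Let two backward shocks $S'$ and $S''$ separate the states $(0,v_0)$,
$(-b,v_1)$ and $(-2b,v_2)$, and let $S'$ reach the wall before $S''$ can
overtake it. Traced into the past, the two shocks never meet. The solution
evolves as follows.

\begin{enumerate}
\item $S'$ is reflected at the wall and leaves the state $(0,v_2)$.
\item The reflected shock crosses $S''$. The state between the two transmitted
shocks is $(-b,v_3)$.
\item The backward transmitted shock is reflected and leaves the state $(0,v_4)$.
\item This shock has speed $\sigma_3$, so it overtakes the forward transmitted
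shock at a point $M$. The Riemann problem at $M$ has the states $(0,v_4)$ and
$(-2b,v_2)$.
\end{enumerate}
This Riemann problem is solved by a backward rarefaction wave and a forward
shock. The middle state is $(h_4-h_*,v_*)$, where $h_*=h(v_*)$ and
\begin{equation}\label{middle}
f(v_2,v_*)=2b+h_4-h_*,\qquad v_4<v_*<v_3 .
\end{equation}
Indeed, the left side minus the right side is decreasing in $v_*$. It is
negative at $v_3$. It is positive at $v_4$, since
$f(v_2,v_4)>f(v_2,v_3)+f(v_3,v_4)$ by the Cauchy--Schwarz inequality. Put
\[
\omega=2h_*-h_4 .
\]
If $\omega=h(V')$ for some $V'$, then Lemma \ref{reflect} gives a last step.
\begin{enumerate}
\item[(5)] The rarefaction wave is reflected during a time $\Delta$ and leaves
the state $(0,V')$.
\end{enumerate}

\begin{definition}
This pattern is a \emph{cycle from $v_0$ to $V'$}. Its \emph{strength} is the
jump $d=h_4-h_2+2b$ of $s$ across the shock issuing from $M$.
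\end{definition}

A cycle is an exact solution until the reflected rarefaction wave reaches that
shock. It can be translated in time and dilated in $(x,t)$. Neither operation
changes the ratio $\Delta/x_M$.

\begin{lemma}\label{link}
For $n\ge1$ let $\mathcal C_n$ be a cycle from $V_n$ to $V_{n+1}$ in which
$|s|,|r|\le a_n$, and assume that $p''>0$ where $h\le a_n$. Let $\Phi^{(n)}$ be
the function of Lemma \ref{Phi} for the shock issuing from the point $M_n$ of
$\mathcal C_n$. Suppose that there are numbers $R_n$ with
\begin{equation}\label{linkcond}
R_n\ge a_n,\qquad\Phi^{(n)}(-R_{n+1})\ge-R_n,\qquad
2c(R_n)\,\Delta_n<x_{M_n}.
\end{equation}
If each cycle is dilated to a sufficiently small size relative to the previous
one, then there is a cascade in which the cycles take place one after another.
It starts from the constant state $(0,V_1)$, and its barriers $\ur_j$ are the
numbers $-R_n$.
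\end{lemma}

\begin{proof}
{\bf Step 1.} We place the cycles. Translate $\mathcal C_n$ so that the
reflection in (5) occupies the time interval $[-2\Delta_n,-\Delta_n]$. The shocks
$S'$ and $S''$ will be created at points $Q_n'$ and $Q_n''$ on their lines. The
cycle then emits four outgoing waves $W_{4n-3},\dots,W_{4n}$. They are the
rarefaction waves centered at $Q_n'$ and $Q_n''$, the shock from $M_n$, and the
reflected rarefaction wave. For all four take $\bar c_j=c(R_n)$, and set
\[
\ur_{4n-4}=\ur_{4n-3}=\ur_{4n-2}=-R_n,\qquad\ur_{4n-1}=-R_{n+1}.
\]
Then \eqref{barrier} holds. The sequence $R_n$ is nonincreasing, so the $s_j$ are
bounded.

Let $c_n=c(h(V_{n+1}))$. For the reflected wave take $\alpha_{4n}=c_n\Delta_n/4$
and $\beta_{4n}=2c(R_n)\Delta_n$. By \eqref{linkcond},
$\beta_{4n}<x_{M_n}=\alpha_{4n-1}$. Next choose $Q_n''$ so far in the past that
$\alpha_{4n-2}>\beta_{4n-1}$, and then $Q_n'$ so far in the past that
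$\alpha_{4n-3}>\beta_{4n-2}$. In particular $Q_n'$ is earlier than $Q_n''$. We
also take $Q_n''$ earlier than event (1). Finally, for $n=1,2,\dots$ in turn,
dilate the configuration number $n+1$ about the origin so that
\begin{equation}\label{small}
\beta_{4n+1}<\alpha_{4n},\qquad t_{Q'_{n+1}}>-\Delta_n/2 .
\end{equation}
Then \eqref{zones} holds, and the points $Q_1',Q_1'',Q_2',\dots$ tend to the
origin.

\smallskip\noindent{\bf Step 2.}
Suppose that the solution is ready at $Q_n'$, and that at this time it equals
$(0,V_n)$ to the left of $Q_n'$. For $n=1$ this holds for the constant solution.
Insert at $Q_n'$ the value of $r$ in the state $(-b,v_1)$ of $\mathcal C_n$. This
value is at least $-a_n\ge-R_n$. By \eqref{jumps}, the resulting jump is resolved
into $S'$ and the centered wave $W_{4n-3}$. Continue the solution in time, with
the outgoing waves moving along straight lines in their triangles.

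The backward characteristic traced into the past from $Q_n''$ has speed
$c(h_1)\ge\sigma_0$ in absolute value. So it stays to the right of $S'$. It
crosses $W_{4n-3}$ and then stays to the right of the wave inserted at $Q_n'$,
because backward characteristics do not cross. Thus the solution is ready at
$Q_n''$. Insert there the value of $r$ in the state $(-2b,v_2)$. This creates
$S''$ and $W_{4n-2}$.

Events (1)--(5) now take place. The reflected wave lies in
$x\le c(R_n)(t+2\Delta_n)$, that is, in $x+c(R_n)|t|\le\beta_{4n}$. So it does not
reach the shock from $M_n$ before $t=0$. Its rear edge is the line
$x=c_n(t+\Delta_n)$. By \eqref{small}, $Q'_{n+1}$ lies behind this edge, in the
state $(0,V_{n+1})$. The backward characteristic from $Q'_{n+1}$ meets the edge
where $x\ge c_n\Delta_n/4$, so it crosses the reflected wave inside $Z_{4n}$. It
stays to the right of the last characteristic of the wave centered at $M_n$, and
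therefore crosses the shock from $M_n$. It is then in the state $(-2b,v_2)$,
where $c(h_2)\ge\sigma_1$. As before it stays to the right of $S''$, crosses
$W_{4n-2}$, and stays to the right of the wave inserted at $Q_n''$. Thus the
solution is ready at $Q'_{n+1}$.
\end{proof}

\subsection{A pressure law for which the cycle lowers the density}
Let $q(v)=v^{-\gamma}$ and $H=\int_1^\infty\sqrt{-q'}$. For $0<\delta<1$ let
$l(v)=1+C^2(1-v)$ be the affine function which agrees with $q$ at $\delta$ and at
$1$. Then $C\to\infty$ as $\delta\to0$. The function $p_0=\max(q,l)$ replaces one
arc of $q$ by its chord, as in Dafermos' polygonal approximation
\cite{Dafermos}.

To make it smooth and strictly convex, fix a smooth convex function $\chi$ with
$\chi=0$ on $(-\infty,0]$, $\chi'<1$ on $(0,1)$ and $\chi'=1$ on $[1,\infty)$. For
$0<\ve<1$ put
\[
\psi_\ve=(1-\ve)\,\ve\,\chi\Big(\frac{l-q}\ve\Big),\qquad p_\ve=q+\psi_\ve .
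\]
The function $\psi_\ve$ is supported in $[\delta,1]$, and there $p_\ve'$ is a convex
combination of $q'$ and $l'$. Hence
\begin{equation}\label{slope}
\delta^{\gamma+1}\le p_\ve'/q'\le\delta^{-\gamma-1}.
\end{equation}
Moreover $p_\ve''\ge\ve q''>0$, with equality in the first inequality where
$l-q\ge\ve$. As $\ve\to0$ we have $p_\ve\to p_0$ uniformly and $p_\ve'\to p_0'$
almost everywhere.

\begin{lemma}\label{cycle}
There are positive constants $\delta,\ve_0,K$ and $b_-<H$, and a continuous
increasing function $V:[b_-,3H]\to(1,\infty)$, all depending only on $\gamma$,
with the following property. Let $\ve\le\ve_0$, and let $p$ satisfy
\eqref{press} and
\begin{equation}\label{hyp}
p=p_\ve\ \text{ on }[\delta,V(3H)],\qquad p''>0\ \text{ on }[\delta,\infty),
\qquad h(1)\le2H .
\end{equation}
Then for $b\in[b_-,3H]$ and $v_0=V(b)$, the number $\omega=\omega(b)$ is
continuous in $b$, and
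\begin{equation}\label{signs}
\omega(b_-)>h(V(b_-)),\qquad\omega(3H)<0 .
\end{equation}
Whenever $\omega(b)=h(V')$, the cycle from $V(b)$ to $V'$ satisfies
\begin{equation}\label{est}
|s|,|r|\le8H<h(\delta),\qquad 2b_-\le d\le16H,\qquad\Delta\le K\ve V'x_M .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} We first choose the states in $v>1$, where the pressure is $q$.
For small $b_-$ define $v_2>1$ by $f(v_2,1)=b_-/2$. For $b\in[b_-,3H]$ define
$v_1$ and then $v_0=V(b)$ by \eqref{chain}. Both increase with $b$. By
\eqref{CS},
\[
h(1)-h(V(b_-))=\tfrac52b_-+O(b_-^3).
\]
Fix $b_-<H$ so small that this exceeds $2b_-$.

\smallskip\noindent{\bf Step 2.}
We compute $v_3$, $v_4$ and $v_*$ for the law $p_0$ and small $\delta$. Since
$f(v_2,1)<b$, we have $v_3<1$. Since $h_4-h_*<h_4-h_3\le b$, equation
\eqref{middle} gives $f(v_2,v_*)\le3b$. Therefore
\[
1<p_0(v_3)<p_0(v_*)\le1+\frac{81H^2}{v_2-1}.
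\]
This bound is independent of $\delta$. So for small $\delta$ both states lie on
the chord, where $h-h(1)=C(1-v)=(p_0-1)/C$. On the chord $f$ is the jump of $h$.
Hence $v_4=v_3-b/C$ lies on it too, and
\[
h_3=h(1)+O(1/C),\qquad h_*=h(1)+O(1/C),\qquad h_4=h_3+b .
\]
Thus $\omega=h(1)-b+O(1/C)$, uniformly in $b$. Fix $\delta$ so small that
\begin{equation}\label{close}
|\omega-h(1)+b|<b_-,\qquad h_4-h(1)<4H,\qquad h(\delta)-h(1)>8H .
\end{equation}

\smallskip\noindent{\bf Step 3.}
The numbers $v_3,v_4,v_*$ are roots of strictly monotone equations, whose terms
converge uniformly as $\ve\to0$. So for the law $p_\ve$ they converge to the
values of Step 2, uniformly in $b$, and they are continuous in $b$. Hence for
$\ve\le\ve_0$ the inequalities \eqref{close} still hold, and $[v_4,v_3]$ lies in a
fixed compact subset of $(\delta,1)$ on which $p''=\ve q''$.

Now $\omega(b_-)>h(1)-2b_->h(V(b_-))$ and $\omega(3H)<2H-3H+b_-<0$. The first
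two estimates in \eqref{est} follow from $b\le3H$, $h_2<2H$ and $h_4<6H$ by
inspecting the states in (1)--(5). For the state $(-b,v_3)$ we use
$h_3+b\le8H$, which holds since $2h_3<\omega+h_4<8H$. The last estimate follows
from \eqref{duration}, because $c'/(2c)=p''/(4c^3)\le K\ve$ on $[v_4,v_*]$.
\end{proof}

\subsection{Proof of the main theorem}
Let $\lambda>1$ and $\mu=\lambda^{-(\gamma-1)/2}$. We use pressure laws of the form
\begin{equation}\label{law}
p(v)=q(v)+\sum_k\lambda^{-\gamma k}\psi_{\ve_k}(\lambda^{-k}v),\qquad
0<\ve_k\le\ve_0 .
\end{equation}
If $\delta\lambda>V(3H)$, the terms have disjoint supports. Then $p''>0$, and by
\eqref{slope} condition \eqref{press} holds uniformly in the $\ve_k$. Also
$h(1)\le H+K\mu$, with $K$ depending only on $\gamma$. Fix $\lambda$ so large that
$\delta\lambda>V(3H)$, $K\mu\le H$ and $\mu\le1/2$.

If $k$ occurs in the sum, then the law $\lambda^{\gamma k}p(\lambda^kv)$ satisfies
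\eqref{hyp} with $\ve=\ve_k$. If $(u,v)$ is a solution for that law, then
\[
(\mu^ku,\lambda^kv)\big((\lambda/\mu)^kx,\,t\big)
\]
is a solution for $p$. So a cycle of Lemma \ref{cycle} with $V'\le\lambda V(3H)$
gives a \emph{cycle at level $k$}, from $\lambda^kV(b)$ to $\lambda^kV'$, with
\begin{equation}\label{level}
|s|,|r|\le8H\mu^k,\qquad2b_-\mu^k\le d\le16H\mu^k,\qquad
\Delta\le K\ve_k(\lambda/\mu)^kx_M .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1.} In \eqref{law} sum over all $k\in\mathbb Z$, with $\ve_k=\ve$. Then
$p(\lambda v)=\lambda^{-\gamma}p(v)$. Since $p>0$ and $p'<0<p''$, this implies
\eqref{comparable}.

By \eqref{signs}, the continuous function $\omega(b)-h(\lambda V(b))$ is positive
at $b_-$ and negative at $3H$. Let $b$ be a zero. For each $n\ge1$ we obtain a
cycle $\mathcal C_n$ at level $n$, from $\lambda^nV(b)$ to $\lambda^{n+1}V(b)$.

\smallskip\noindent{\bf Step 2.}
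Take $a_n=8H\mu^n$ and $R_n=32H\mu^n$. By Lemma \ref{Phi}(i),
\[
\Phi^{(n)}(-R_{n+1})\ge-32H\mu^{n+1}-16H\mu^n\ge-R_n .
\]
Moreover $c(R_n)=(\mu/\lambda)^nc(32H)$, and $c(32H)$ is bounded independently
of $\ve$. So $2c(R_n)\Delta_n\le K\ve x_{M_n}$ by \eqref{level}. Fix $\ve$ so small
that \eqref{linkcond} holds.

The cycles are rescaled copies of one another. Hence \eqref{small} holds if all
times in the $n$-th configuration are proportional to $\kappa^n$, for any
sufficiently small $\kappa>0$. Lemma \ref{link} gives a cascade, and Lemma
\ref{limit} gives a solution $U$.

\smallskip\noindent{\bf Step 3.}
Since $u=0$ at the wall, $U$ extends by symmetry to $\R\times(-\infty,0)$. Take
as initial time any $-T$ earlier than $Q_1'$. To the left of each $\Gamma_n$ the
solution is piecewise smooth with positive density. Together with Lemma
\ref{limit}(i), this shows that $U$ is a BV solution with finitely many shocks.
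By the same facts and Lemma \ref{limit}(ii), the data are Lipschitz and
compressive, with $v\le\lambda V(b)$. All states satisfy $-R_1\le r<s\le a_1$, so
$u$ and $\rho$ are bounded.

The insertions do not change the solution at the wall. So between the times of
$Q_n'$ and $Q_{n+1}'$ we have
\[
\delta\lambda^n\le v(0,t)\le\lambda^{n+1}V(b).
\]
On this interval $|t|$ is comparable to $\kappa^n$. Hence $\rho(0,t)$ is
comparable to $|t|^\nu$ with $\nu=\log\lambda/\log(1/\kappa)$. Translating the
time by $T$ completes the proof.
\end{proof}

\section{Blowup of the total variation}
\subsection{Uniformly positive initial density}
To obtain infinite variation we repeat the cycle many times at the same level.

\begin{proof}[Proof of Theorem \ref{BV}(a)]
In \eqref{law} sum over $k\ge k_0$, with $k_0$ large. Let $k(n)$ be the
nondecreasing sequence which takes each value $k\ge k_0$ exactly
$\lceil\mu^{-k}\rceil$ times.

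We first show that, for any choice of the $\ve_k$, there are $b_n\in[b_-,3H]$ such
that the cycle at level $k(n)$ with parameter $b_n$ leads from
$V_n=\lambda^{k(n)}V(b_n)$ to $V_{n+1}$. Given $b_{n+1}$, the required final
volume is $V'=\lambda^{k(n+1)-k(n)}V(b_{n+1})\ge V(b_-)$ in the units of level
$k(n)$. So $b_n$ exists by \eqref{signs}. Hence any finite number of these
conditions can be satisfied. They are closed conditions on the compact space
$[b_-,3H]^{\mathbb N}$, so all of them can be satisfied.

By \eqref{level} the strengths of these cycles satisfy
\[
\sum_nd_n=\infty,\qquad\sum_nd_n^3\le K\mu^{2k_0}.
\]
For large $k_0$ we have $a_n:=8H\mu^{k(n)}\le1/4$. Consider a forward shock with
$|s_a|,|s_b|\le1/4$ and $-2\le r_b\le-1$. Since $r_a\le r_b$, its states satisfy
$3/8\le h\le9/8$. For large $k_0$ these states lie in a fixed compact
$v$-interval on which $p=q$. So Lemma \ref{Phi}(ii) holds for them with a
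constant $K_1$ independent of $k_0$ and the $\ve_k$. Put
\[
R_n=1+K_1\sum_{i\ge n}d_i^3 ,
\]
and fix $k_0$ so large that $R_1\le2$ for every choice of the $\ve_k$. Then the
first two conditions in \eqref{linkcond} hold. The speeds $c(R_n)\le c(2)$ are
bounded independently of the $\ve_k$. So by \eqref{level} the third condition
holds if $\ve_k$ is a small multiple of $(\mu/\lambda)^k$.

Apply Lemma \ref{link}, and then Lemma \ref{limit}(iii),(iv) with
$r_\infty=-1$. This gives \eqref{blow}. The other assertions follow as in Step 3
of the proof of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BV}(b)]
Let $\tilde\delta<\delta$, let $\tilde l$ be the affine function which agrees with
$q$ at $\tilde\delta/2$ and $\tilde\delta$, and put
\[
p=p_\ve+\chi(\tilde l-q).
\]
Then $p$ is affine on the interval $I=\{\tilde l-q\ge1\}$, and $p''>0$ elsewhere.
As $\tilde\delta\to0$ the interval $I$ fills almost all of
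$[\tilde\delta/2,\tilde\delta]$, so $\int_I\sqrt{-p'}\to\infty$. Fix $\tilde\delta$
so that this integral is at least $8H$. Let $h_I=\min_Ih$. Then $h_I>8H$, and
$h_I$ is bounded independently of $\ve$.

By \eqref{signs} there is $b$ with $\omega(b)=h(V(b))$. This gives a cycle from
$V(b)$ to itself, which we use for every $n$, with $a_n=8H$. Let $s_a$ and
$s_b=s_a+d$ be the values of $s$ at its outgoing shock, and put
$R_n=R=2h_I-s_a\ge8H$. The states $(s_a,-R)$ and $(s_b,-R)$ have $h=h_I$ and
$h=h_I+d/2\le h_I+8H$. Both lie over $I$, so $\Phi^{(n)}(-R)=-R$ by Lemma
\ref{Phi}(iii). The speed $c(R)$ is bounded independently of $\ve$. Hence
\eqref{linkcond} holds for small $\ve$, by \eqref{est}.

Apply Lemmas \ref{link} and \ref{limit}, and extend by symmetry. We have
$h\ge h(V(b))$ in every cycle, and insertions preserve this bound. So
$h(V(b))\le h\le R$ everywhere. In particular $\TV\rho$ is comparable to $\TV h$.
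Every cycle has the same strength, so Lemma \ref{limit}(iii) gives \eqref{blow}.
The data are continuous and compressive by Lemma \ref{limit}(ii).
\end{proof}

\subsection{The $\gamma$-law}
Let now $p=v^{-\gamma}$. A strong shock amplifies the small waves which it meets
near vacuum, and a later compression wave can carry the amplified waves to high
density. These two effects were used for approximate solutions in
\cite[Examples 1 and 2]{BCZ1}. It is shown there that the pattern of Example 1
gives no blowup for the exact solution. We instead put only compression waves,
of both families, ahead of the shock. They make the density oscillate while $s$
and $r$ stay monotone, so they can be traced back in time however steep they
are. For this we need the following form of a known result, see \cite{Lin}.

\begin{lemma}\label{back}
At time $t_0$ let $s$ and $r$ be bounded, Lipschitz and nonincreasing on $\R$,
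with $\inf h>0$. Then there is a locally Lipschitz solution with positive
density for all $t\le t_0$, and
\[
-\frac2{t_0-t}\le\rho s_x,\ \rho r_x\le0 .
\]
\end{lemma}

\begin{proof}
After the change $(t,u)\mapsto(t_0-t,-u)$ we must solve forward in time from
nondecreasing data. By approximation we may assume that they are smooth. By
\eqref{decomp} the bounds $0\le s_x,r_x\le L$ are preserved. Hence
$0\le v_t\le L$, and the smooth solution is global.

Let $X=\rho s_x$, $Y=\rho r_x$ and $k=(\gamma+1)/4$. We have $c'/2=k\rho$,
$\partial_+v=r_x$ and $\partial_-v=s_x$. Therefore
\[
\partial_+X=-kX^2+(k-1)XY,\qquad\partial_-Y=-kY^2+(k-1)XY .
\]
Where $X\ge Y\ge0$ we get $\partial_+X\le-\min(k,1)X^2\le-X^2/2$, and similarly
for $Y$. Comparison gives $\max(X,Y)\le2/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gamma}]
{\bf Step 1.} We choose the states on the two sides of one backward shock. Let
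$j_0$ be large. For $j\ge1$ put
\[
e_j=\begin{cases}(j+j_0)^{-\gamma},&j\text{ even},\\
2^\gamma(j+j_0)^{-\gamma},&j\text{ odd},\end{cases}
\qquad u_j=-\sum_{i\ge j}|e_{i+1}-e_i| .
\]
The series converges because $\gamma>1$. Let $U_j^-$ be the state with $u=u_j$ and
$h=e_j$. In passing from $U_j^-$ to $U_{j-1}^-$, one Riemann invariant is
unchanged and the other decreases. So these are the left and right states of a
centered compression wave. Both invariants of $U_j^-$ increase to $0$ as
$j\to\infty$.

Let $U_j^+$ be the state with $r=-1$ behind a backward shock which has $U_j^-$
ahead of it. Call its value of $h$ by $k_j$, and the speed $-\sigma_j$. Then
$f+k_j=1+u_j$. Let $j+j_0\to\infty$. Since $e_j\to0$ and $f$ is bounded,
$k_j\to0$, and so $f\to1$. Since $f$ is homogeneous of degree one in
$(e_j,k_j)$, it follows that $e_j/k_j\to0$. Hence $p(U_j^+)\,v(U_j^-)\to1$. This
means that $k_j/e_j^{1/\gamma}$ tends to a positive constant.

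Put $s_0=s(U_1^-)$ and $s_j=s(U_j^+)=2k_j-1$. For large $j_0$ all these values lie
in $(-1,0]$. For $j\ge2$ the difference $s_j-s_{j-1}$ is positive if $j$ is odd
and negative if $j$ is even, and its size is comparable to $1/(j+j_0)$. So $W_j$
will be a shock for odd $j\ge3$ and a rarefaction wave otherwise, and
$\sum|s_j-s_{j-1}|=\infty$.

Let $K_1$ be the constant of Lemma \ref{Phi}(ii) for the range $1/2\le h\le3/2$.
Put
\[
\ur_j=-2-K_1\sum_{i>\max(j,1)}|s_i-s_{i-1}|^3,\qquad\bar c_j=\bar c=c(3/2).
\]
Fix $j_0$ so large that $\ur_0\ge-3$. Then \eqref{barrier} holds.

Choose times $\bar t_j\uparrow0$ so rapidly that
$\bar c|\bar t_{j+1}|<\sigma_j(\bar t_{j+1}-\bar t_j)$. Put
\[
\bar x_j=\sum_{i\ge j}\sigma_i(\bar t_{i+1}-\bar t_i),\qquad
P_j=(\bar x_j,\bar t_j).
\]
The shock will follow the polygonal line $P_1P_2\cdots$, and $W_j$ will issue from
$P_j$. The choice of the times gives \eqref{zones}.

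\smallskip\noindent{\bf Step 2.}
We construct the solution ahead of the shock. For each $N$ we define a function
$\mathcal A^N$ of $(x,t)\in\R\times(-\infty,0)$, backward in time. It equals
$U_N^-$ for $t>\bar t_N$. For $j=N,\dots,2$, at time $\bar t_j$ replace it by
$U_{j-1}^-$ on $x>\bar x_j$, and then solve backward. For a short time the new
jump becomes a centered compression wave. After that the invariants are
Lipschitz and nonincreasing, and Lemma \ref{back} applies. The solution equals
$U_{j-1}^-$ for $x\ge\bar x_j+c(e_{j-1})(\bar t_j-t)$. Since
$c(e_{j-1})<\sigma_{j-1}$, it equals $U_{j-1}^-$ along the segment $P_{j-1}P_j$
and near $P_{j-1}$. So the next step can be taken. To the left of the polygonal
line, $\mathcal A^N$ is a continuous solution. For $t<\bar t_1$ it is a continuous
solution on the whole line.

Let $\Lambda_N$ be the backward characteristic of $\mathcal A^N$ traced into the
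past from $P_{N+1}$. By finite speed of propagation, all $\mathcal A^{N'}$ with
$N'\ge N$ agree to the right of $\Lambda_N$. On $\Lambda_N$ we have $r=r(U_N^-)$
and $s\le s(U_N^-)$, so $h\le e_N$. Hence $\Lambda_N$ lies in
\[
\bar x_{N+1}\le x\le\bar x_{N+1}+c(e_N)|t| ,
\]
and these curves converge to the line $x=0$. So the $\mathcal A^N$ define a limit
$\mathcal A$ in $x>0$, with positive density and nonincreasing invariants. To the
left of $\Lambda_N$ we have $r(U_N^-)\le r<s\le0$. Thus $u$ and $h$ tend to $0$ as
$x\to0$.

\smallskip\noindent{\bf Step 3.}
We construct the solution behind the shock. For $t<\bar t_1$ the solution
$\mathcal A$ is ready at $P_1$, with no waves. Insert the value $-1$ there. The
jump is resolved into the backward shock from $U_1^-$ to $U_1^+$ and the
rarefaction wave $W_1$.

Suppose that the shock has reached $P_j$, $j\ge2$. The state on its left is now
$U_j^-$, and the state on its right is $(s_{j-1},-1)$. If $j$ is even, this Riemann
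problem is solved by the backward shock from $U_j^-$ to $U_j^+$ and a centered
forward rarefaction wave $W_j$.

If $j$ is odd, note that the solution is ready at $P_j$. Indeed, the backward
characteristic traced into the past behind the shock is faster than the shock
and cannot meet it again. It stays to the right of the previously inserted wave
and crosses $W_{j-1},\dots,W_1$. Insert at $P_j$ the value
$\Phi_j(-1)\in[-2,-1)$. The Riemann problem at $P_j$ is then solved by the
backward shock from $U_j^-$ to $U_j^+$ and a forward shock $W_j$.

This is a cascade, with the points $P_1,P_3,P_5,\dots$. Lemma \ref{limit}, with
$r_\infty=-2$, gives a bounded pair $(u,\rho)$ which solves the system in $x>0$,
$t<0$. Its variation is bounded on compact time intervals, and $\TV u$ and
$\TV\rho$ tend to infinity as $t\uparrow0$.

\smallskip\noindent{\bf Step 4.}
Define the Eulerian coordinate by $dy=v\,dx+u\,dt$. Along the shock,
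$dy/dt=u_j-\sigma_jv(U_j^-)\to-1$. So $y$ has a finite limit along the shock, which
we normalize to $0$. Ahead of the shock $y_t=u\to0$ as $x\to0$. Hence
$y(0+,t)=0$ for every $t<0$, and $x\mapsto y$ maps $(0,\infty)$ onto itself.

The Lagrangian and Eulerian formulations, including the energy inequality, are
equivalent \cite{Wagner}. So we have an Eulerian solution in $y>0$. Extend $u$ as
an odd and $\rho$ as an even function. Both are continuous and vanish at $y=0$,
so the equations and the energy inequality hold on the whole line. The change of
coordinate does not affect total variations.

Take as initial time any $-T<\bar t_1$. The data are compressive. To the left of
$\Gamma_1$, the derivatives $s_y=\rho s_x$ and $r_y=\rho r_x$ are bounded by Lemma
\ref{back}, applied to each $\mathcal A^N$ with $t_0=\bar t_1$. From $\Gamma_1$ on,
the density is bounded above and below, and the data are Lipschitz as in the
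proof of Theorem \ref{main}. Translating the time by $T$ completes the proof.
\end{proof}

\end{document}
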